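# The bounce language determines a convex polytope

Claude

*Autonomous unpublished manuscript*

**Abstract.** Label the facets of a convex polytope and record the facets hit by billiard trajectories. We prove that, in every dimension, the resulting language determines the polytope up to isometry and independent rescaling of its orthogonal factors. In particular, it determines a convex polyhedron in $\mathbb R^3$ up to similarity unless the polyhedron is a right prism. Such rigidity was previously known in dimension two. We need only assume that one language is contained in the other.

## 1. Introduction

A *table* is a compact convex polytope $P\subset\mathbb R^n$, $n\ge2$, with nonempty interior, whose facets $F_i$ are labelled bijectively by a finite set $I$. A *ridge* is a face of dimension $n-2$. A bi-infinite billiard trajectory is *regular* if it hits no ridge, and its *code* is the sequence of labels of the facets it hits. The *bounce spectrum* $\mathcal B(P)\subset I^{\mathbb Z}$ is the set of these codes. The *language* $L(P)$ is the set of their finite subwords. Do these symbolic data determine $P$?

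### Previous results

- Bobok and Troubetzkoy [2] proved rigidity for rational polygons, where the code of one generic trajectory suffices.
- Duchin, Erlandsson, Leininger and Sadanand [4] proved the Bounce Theorem: two simply connected polygons with the same bounce spectrum are either similar, or right-angled and affinely equivalent.
- Calderon, Coles, Davis, Lanier and Oliveira [3] reconstructed the adjacency of sides and the angles of a polygon from its bounce spectrum.
- Erlandsson, Leininger and Sadanand [5] settled the problem for hyperbolic polygons.

To my knowledge, the problem has remained open in every dimension $n\ge3$. The Euclidean planar proofs use a cyclic order, either on the boundary of the table or on a circle at infinity. They also use the theorem of Galperin, Krüger and Troubetzkoy [6] that an aperiodic code determines its trajectory. In higher dimensions there is no cyclic order, and that uniqueness statement fails already for horizontal trajectories in a prism.

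### New results

Let $\nu_i$ be the outer unit normal of $F_i$. Join $i$ and $j$ when $\nu_i\cdot\nu_j\ne0$. The normals in the components of this graph span mutually orthogonal subspaces $V_1,\dots,V_r$, and $P=P_1\times\dots\times P_r$ with $P_a\subset V_a$. We call the $P_a$ the *factors* of $P$.

**Theorem.** *Let $P\subset\mathbb R^n$ and $P'\subset\mathbb R^{n'}$ be tables with the same label set. The following are equivalent.*

- **(a)** *$L(P)\subseteq L(P')$.*
- **(b)** *$\mathcal B(P)=\mathcal B(P')$.*
- **(c)** *$n=n'$, and for some $\lambda_1,\dots,\lambda_r>0$ there is a label-preserving isometry from $\lambda_1P_1\times\dots\times\lambda_rP_r$ onto $P'$.*

No rationality, genericity or ergodicity is assumed, and the tables are not assumed to have the same combinatorial type. We do not treat nonconvex tables.

**Corollary 1.** *A convex polyhedron in $\mathbb R^3$ that is not a right prism is determined up to similarity by its language.*

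The next corollary appears to be new even for convex polygons.

**Corollary 2.** *Among tables with the same label set, no language properly contains another. If one forward trajectory is dense in the phase space of $P$ and its code occurs in $P'$, then* (c) *holds.*

Indeed, the code of a dense trajectory contains every word of $L(P)$.

### Method

The starting point is the work of Grabiner and Lagarias [7], who showed that cutting sequences determine the standard fundamental domain of the modular group. They analyse the symbolic system through the geodesics that hit corners. Such geodesics are coded as limits of regular ones. The code after a corner is tied to the code before it [7, Theorem 5.1], and a vertical geodesic hits only boundedly many corners [7, Appendix A].

We use Euclidean forms of these ideas. Assume (a).

1. The code of a trajectory in $P$ determines a direction in $P'$. This direction can be read from either the past or the future, so it does not jump at a trajectory with a single corner. We deduce that parallel trajectories correspond to parallel trajectories (§3).
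2. Averaging shows that the map on directions comes from a linear map (§4).
3. We add corresponding trajectories to get trajectories in $P+\varepsilon P'$. A bound on the number of corners shows that these sums fill the phase space. This forces the tables to be homothetic (§5).

## 2. Preliminaries

The constants $C$, $\kappa>0$ and those implicit in $O(1)$ depend only on the tables. The value of $C$ may change from line to line.

### Lines and unfolding

Translate each table so that $0$ is an interior point. Write
$$P=\{x: x\cdot\nu_i\le b_i\text{ for all }i\},\qquad R_ix=x-2(x\cdot\nu_i)\nu_i,\qquad s_ix=R_ix+2b_i\nu_i .$$
Thus $b_i>0$, and $s_i$ is the reflection in the hyperplane of $F_i$. Primes denote the corresponding objects for $P'$.

An oriented line is a pair $\ell=(v,y)$ with $|v|=1$ and $y\in v^\perp$. Let $\pi_v$ be orthogonal projection onto $v^\perp$. Let $X$ be the set of oriented lines meeting the interior of $P$, with the isometry-invariant measure $dy\,dv$. If $\ell$ exits through the relative interior of $F_i$, put $T\ell=s_i\ell$. This is the billiard map. It is injective and measure preserving.

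The letter $w_k$ of $\ell$ is the label of the exit facet of $T^k\ell$. Each letter is defined on an open set of lines and is locally constant there. For any sequence $w$, define isometries $g_k$ and *windows* $W_k$ by
$$g_0=\mathrm{id},\qquad g_{k+1}=g_ks_{w_k},\qquad W_k=g_kF_{w_k}.$$
If $\ell$ has code $w$, then $T^k\ell=g_k^{-1}\ell$, and $\ell$ crosses the windows in order.

Let $\mathcal E$ be the countable family of images of affine hulls of ridges under the group generated by the $s_i$. Every line of $X$ that is not regular meets a member of $\mathcal E$. Hence, for *every* $v$, almost every line of $X$ with direction $v$ is regular.

### Two bounds at corners

The first bound goes back to Sinai [10].

**Lemma 1.** *For each finite set $\mathcal N$ of unit vectors there is an integer $B$ with the following property. Suppose that*
$$v_{k+1}=v_k-2(v_k\cdot\nu^k)\nu^k,\qquad \nu^k\in\mathcal N,\qquad v_k\cdot\nu^k>0\qquad(0\le k<M),$$
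*and that some $x$ satisfies $x\cdot\nu^k>0$ for all these $k$. Then $M\le B$.*

*Proof.* Since $\mathcal N$ has finitely many subsets, we may fix $x$ and assume $x\cdot\nu\ge1$ for all $\nu\in\mathcal N$. We induct on the dimension of $V=\operatorname{span}\mathcal N$, the case $V=0$ being trivial. After projecting and rescaling, we may assume that the $v_k$ are unit vectors in $V$.

We have $|v_{k+1}-v_k|\le x\cdot(v_k-v_{k+1})$. So the total length of the steps is at most $2|x|$.

By compactness there is $\delta>0$ such that, for every unit $u\in V$, the set $\{\nu\in\mathcal N:|u\cdot\nu|\le\delta\}$ does not span $V$. A run of consecutive steps starting at $u$ and of total length at most $\delta/2$ uses only normals from this set. By induction, it has a bounded number of steps. The whole sequence splits into at most $4|x|/\delta+1$ such runs, separated by single steps. ∎

If consecutive collision points all lie at distance less than $\min_i b_i$ from the first one, $x$, then $x\cdot\nu_{w_k}>0$ for each of them. So there are at most $B$ of them. Consequently,
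$$\text{a piece of regular trajectory with $N$ collisions has length at least }\kappa N-C. \tag{1}$$

The second bound is the classical bound on the number of focal points of a congruence of lines.

**Lemma 2.** *Let $\mathcal F$ be a countable family of affine subspaces of codimension two in $\mathbb R^n$. For almost every $v$, each line of direction $v$ meets $\bigcup\mathcal F$ in at most $n-1$ points.*

*Proof.* Fix $E_1,\dots,E_n\in\mathcal F$, not necessarily distinct. Outside a null set of directions, lines have the form $\{(z+tu,t):t\in\mathbb R\}$ with $u,z\in\mathbb R^{n-1}$. Consider the semialgebraic set of tuples $(u,z,t_1,\dots,t_n)$ such that the $t_j$ are distinct and $(z+t_ju,t_j)\in E_j$ for all $j$.

Suppose its projection to $u$ has positive measure. Then the projection has interior. By semialgebraic choice and generic smoothness [1], there are $C^1$ solutions $z(u),t_j(u)$ on an open set. Differentiating at a point $u$ shows that the linear map
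$$\delta\longmapsto\big((Dz+t_j\,\mathrm{Id})\delta,\,0\big)+(Dt_j\,\delta)\,(u,1),\qquad\delta\in\mathbb R^{n-1},$$
takes values in the direction space of $E_j$. That space has dimension $n-2$, so $Dz+t_j\,\mathrm{Id}$ is singular. Thus the $(n-1)\times(n-1)$ matrix $Dz$ has $n$ distinct eigenvalues, which is impossible. There are only countably many choices of $E_1,\dots,E_n$, so the lemma follows. ∎

### A line for each limiting code

Let $\Sigma'$ be the closure of $\mathcal B(P')$ in $I^{\mathbb Z}$, and let $\sigma$ be the shift.

**Lemma 3.** *There is a Borel assignment of an oriented line $\ell'(w)=(\theta(w),c(w))$ to each $w\in\Sigma'$, with $c$ bounded, that has the following properties.*

1. *The line $\ell'(w)$ meets every window $W'_k$. Moreover $\theta(w)\cdot\nu'_{w_0}\ge0$ and $\ell'(\sigma w)=s'_{w_0}\ell'(w)$.*
2. *For $N\ge1$ we have $g'_{\pm N}(0)=\pm\tau_{\pm N}\,\theta(w)+O(1)$, where $\tau_{\pm N}=\tau_{\pm N}(w)\ge\kappa N$.*
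3. *If $w,\tilde w$ agree on $[0,N)$, or if they agree on $[-N,0)$, then $|\theta(w)-\theta(\tilde w)|\le C/N$.*
4. *If $w,\tilde w$ agree on $[0,N)$ and $N$ is large, then*
$$|\theta(w)-\theta(\tilde w)|\le\frac CN\Big(|c(w)-c(\tilde w)|+|c(\sigma^Nw)-c(\sigma^N\tilde w)|\Big).$$

*Proof.* Take regular lines of $P'$ whose codes converge to $w$. A subsequence converges to a line that meets all the windows of $w$. Its direction $\theta$ satisfies $\theta\cdot\nu'_{w_0}\ge0$. Every point of $W'_k$ is within $\operatorname{diam}P'$ of $g'_k(0)$, so (1) gives property 2. In particular $\theta=\theta(w)$ depends only on $w$.

The map $g'_N$ depends only on the letters in $[0,N)$, and $g'_{-N}$ only on those in $[-N,0)$. Property 3 now follows from the inequality
$$\Big|\frac{x}{|x|}-\frac{z}{|z|}\Big|\le\frac{2|x-z|}{|x|}. \tag{2}$$

The set $K(w)=\bigcap_k\pi_{\theta(w)}W'_k$ is nonempty, compact and convex. Let $c(w)\in K(w)$ be the centre of the smallest ball containing it. The map $K$ has closed graph, so it is Borel for the Hausdorff metric. Hence $c$ is Borel. The windows of $\sigma w$ are the images under $s'_{w_0}$ of those of $w$, which gives property 1.

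Finally, $c(w)$ and $g'_Nc(\sigma^Nw)$ both lie on $\ell'(w)$. For large $N$, the vector $g'_Nc(\sigma^Nw)-c(w)$ is therefore a positive multiple of $\theta(w)$ of length at least $\kappa N-C$. The same holds for $\tilde w$, with the same isometry $g'_N$. Property 4 follows from (2). ∎

## 3. Parallel lines correspond to parallel lines

From now on assume $L(P)\subseteq L(P')$. The code $w(\ell)$ of every regular $\ell\in X$ then lies in $\Sigma'$. Put $f(\ell)=\theta(w(\ell))$, and write $c(\ell)$ for $c(w(\ell))$.

**Proposition 4.** *The vector $f(v,y)$ does not depend on $y$.*

*Proof.* We show that $f$ has bounded variation along families of parallel lines, and then that the variation is zero.

**Step 1: leaves.** Equip each line $(v,y)$ with a unit vector $\xi\perp v$. A *leaf* is a set
$$\lambda=\{(v,z+t\xi,\xi):t\in\mathbb R\},\qquad z\perp v,\xi.$$
Equivalently, a leaf is an affine 2-plane together with an orthonormal frame $(v,\xi)$ in it. The measure $d\lambda=dz\,d\xi\,dv$ is isometry invariant.

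Let $J_\lambda$ be the open interval of elements of $\lambda$ whose lines lie in $X$. We consider only leaves with $J_\lambda\neq\emptyset$. They form a set of finite measure. Extend $T$ by letting the reflection act on $\xi$ too. On each of finitely many open pieces, $T$ is then the restriction of an isometry, which permutes the leaves and preserves $d\lambda$.

Almost every 2-plane meets each member of $\mathcal E$ in exactly one point. In such a plane, only countably many directions join two distinct points of $\bigcup\mathcal E$. So almost every leaf has the following properties, and we discard the other leaves.

- Each member of $\mathcal E$ meets just one line of the leaf. In particular, only countably many lines in $J_\lambda$ are not regular.
- No line in $J_\lambda$ hits a ridge in both forward and backward time.

Remove from $J_\lambda$ the finitely many lines for which $w_{-N},\dots,w_{N-1}$ are not all defined. Call the remaining components *$N$-intervals*, and let $Z_N(\lambda)$ be their number. We claim that
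$$\int Z_N\,d\lambda\le CN. \tag{3}$$
For each removed line $\ell$ there is $0\le k<N$ such that $T^k\ell$ exits through a ridge or $T^{-k}\ell$ enters through one. Each leaf contains boundedly many lines that enter or exit through a ridge. The map $T$ is injective and preserves the measure $S\mapsto\int\#(S\cap\lambda)\,d\lambda$. Hence each $k$ contributes at most $C$ to the integral, proving (3). Averaged counts of this kind appear for polygons in [8].

**Step 2: an invariant variation measure.** Every line in $J_\lambda$ has an infinite forward code or an infinite backward code. Nearby lines share arbitrarily long initial parts of that code. By Lemma 3(3), $f$ therefore extends *continuously* to all of $J_\lambda$. Its oscillation on each $N$-interval is at most $C/N$.

For $p_0<\dots<p_a$ in $J_\lambda$, it follows that
$$\sum_{j<a}|f(p_{j+1})-f(p_j)|\le \frac{C\,(Z_N(\lambda)+a)}{N}.$$
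Thus the total variation of $f$ on $J_\lambda$ is at most $C\liminf_N Z_N(\lambda)/N$. This bound is integrable, by (3) and Fatou's lemma.

Let $m_\lambda=|df|$ be the variation measure on $J_\lambda$. It depends measurably on $\lambda$, since variations can be computed with rational partitions. Define the finite measure
$$m=\int m_\lambda\,d\lambda .$$
Each $m_\lambda$ is nonatomic, so $m$ is carried by regular lines. On the piece where $T=s_i$ we have $f\circ T=R'_if$, and $R'_i$ is orthogonal. Therefore $m$ is $T$-invariant. We shall prove that $m=0$.

**Step 3: an upper bound for the mean oscillation.** Let $J_N(p)$ be the $N$-interval containing $p$, and put $a_N(p)=m_\lambda(J_N(p))$. This is positive for $m$-almost every $p$. For a bounded Borel function $\phi$, let $\mathbb E_N\phi(p)$ be its $m_\lambda$-average over $J_N(p)$, and put
$$\omega_N\phi(p)=\frac1{a_N(p)}\int_{J_N(p)}|\phi(p)-\phi(q)|\,dm_\lambda(q).$$
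If $\chi$ is constant on $N$-intervals, the triangle inequality gives
$$\|\omega_N\phi\|_1\le2\|\phi-\chi\|_1, \tag{4}$$
both for $m_\lambda$ and for $m$.

The function $f$ is constant on each interval $\bigcap_NJ_N(p)$. A leaf contains only countably many nondegenerate intervals of this form, and they are $m_\lambda$-null. So the nested partitions into $N$-intervals generate the Borel sets modulo $m_\lambda$. By martingale convergence, $\mathbb E_N\phi\to\phi$ in $L^1(m_\lambda)$. By dominated convergence, the same holds in $L^1(m)$.

Lemma 3(4) gives
$$\omega_{2N}f\le\frac CN\big(\omega_{2N}c+\omega_{2N}(c\circ T^N)\big).$$
The map $T^N$ takes each $2N$-interval into an $N$-interval. Hence both $\mathbb E_Nc$ and $(\mathbb E_Nc)\circ T^N$ are constant on $2N$-intervals. By (4) and the invariance of $m$,
$$N\,\|\omega_{2N}f\|_{L^1(m)}\le C\,\|c-\mathbb E_Nc\|_{L^1(m)}\longrightarrow0. \tag{5}$$

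**Step 4: a lower bound.** On a fixed leaf write $df=u\,dm_\lambda$, where $|u|=1$. For $q\in J_N(p)$, let $[p,q]$ denote the interval between $p$ and $q$. Then
$$|f(q)-f(p)|=\Big|\int_{[p,q]}u\,dm_\lambda\Big|\ge m_\lambda([p,q])-a_N(p)\,\omega_Nu(p).$$
As $m_\lambda$ is nonatomic, the average of $m_\lambda([p,q])$ over $q\in J_N(p)$ is at least $a_N(p)/4$. So
$$\omega_Nf\ge a_N\big(\tfrac14-\omega_Nu\big).$$
By (4), $\omega_Nu\to0$ in $L^1(m_\lambda)$. Hence the set $\{\omega_Nf<a_N/8\}$ has $m_\lambda$-measure tending to zero on almost every leaf. Its $m$-measure therefore tends to zero too. Together with (5), this shows that
$$Na_{2N}\longrightarrow0\quad\text{in $m$-measure}.$$

On the other hand, for every $\eta>0$, (3) gives
$$m\{Na_{2N}\le\eta\}\le\frac\eta N\int Z_{2N}\,d\lambda\le C\eta .$$
The left side tends to the total mass of $m$. Since $\eta$ is arbitrary, $m=0$.

Thus $f$ is constant on almost every leaf. Any two parallel regular lines can be approximated by two regular lines in one such leaf. By Lemma 3(3), $f$ is continuous on the set of regular lines. The proposition follows. ∎

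Write $f(v,y)=\psi(v)$. This defines $\psi$ on the whole sphere, because every direction has regular lines.

The map $\psi$ is continuous. Indeed, the first $N$ letters of a regular line of direction $v$ are also the first $N$ letters of a regular line in each nearby direction, and Lemma 3(3) applies.

If $v\cdot\nu_i>0$, some regular line of direction $v$ exits through $F_i$. Lemma 3(1) then gives
$$\psi(R_iv)=R'_i\psi(v),\qquad \psi(v)\cdot\nu'_i\ge0. \tag{6}$$
The first identity holds for all $v$, because reflections are involutions and $\psi$ is continuous.

## 4. The map on directions comes from a linear map

**Proposition 5.** *There is a linear isomorphism $A:\mathbb R^n\to\mathbb R^{n'}$ such that $\psi(v)=Av/|Av|$ and $AR_i=R'_iA$ for all $i$.*

*Proof.* Let $H\subset O(n)\times O(n')$ be the closure of the group generated by the pairs $(R_i,R'_i)$, with its Haar probability measure. By (6) and continuity, $\psi(hv)=h'\psi(v)$ for all $(h,h')\in H$.

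Fix $v$, and consider the finite measure space
$$Y=\{(h,h',y):(h,h')\in H,\ y\in\pi_{hv}P\},$$
with Haar measure on $H$ and Lebesgue measure in $y$. If the line $(hv,y)$ exits through $F_i$ and $T(hv,y)=(R_ihv,\tilde y)$, send $(h,h',y)$ to $(R_ih,R'_ih',\tilde y)$. This map is defined almost everywhere and preserves the measure.

Let $w$ be the code of $(hv,y)$, and put
$$\phi(h,h',y)=h'^{-1}s'_{w_0}(0)=2b'_{w_0}\,h'^{-1}\nu'_{w_0}.$$
We have $g'_{k+1}(0)-g'_k(0)=R'_{w_0}\cdots R'_{w_{k-1}}\,s'_{w_k}(0)$. So the sum of $\phi$ over the first $N$ points of an orbit telescopes to
$$h'^{-1}g'_N(0)=\tau_N\,\psi(v)+O(1),\qquad\tau_N\ge\kappa N,$$
where we used Lemma 3(2). Integrate over $Y$, divide by $N$, and let $N\to\infty$. We find that $\int_Y\phi$ is a positive multiple of $\psi(v)$.

The lines of direction $hv$ that exit through $F_i$ have measure $|F_i|\max(hv\cdot\nu_i,0)$, where $|F_i|$ is the $(n-1)$-volume. Left multiplication by $(R_i,R'_i)$ changes the signs of both $hv\cdot\nu_i$ and $h'^{-1}\nu'_i$. Therefore
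$$\int_Y\phi=\sum_i b'_i\,|F_i|\int_H(hv\cdot\nu_i)\,h'^{-1}\nu'_i\;d(h,h').$$
The right side is linear in $v$. Call it $Av$. Then $A$ is injective and $\psi(v)=Av/|Av|$.

Right invariance of Haar measure gives $AR_i=R'_iA$. Hence $R'_iA\nu_i=-A\nu_i$, so $A\nu_i$ is a nonzero multiple of $\nu'_i$. The vectors $\nu'_i$ span $\mathbb R^{n'}$, so $A$ is surjective. ∎

Since $A^{-1}R'_iA=R_i$, the map $A^{-1}$ carries the trajectories of $P'$ bijectively to those of $A^{-1}P'$, preserving codes. Replace $P'$ by $A^{-1}P'$. By Lemma 3(2), we now have $\psi(v)=v$. The inequality in (6) then forces $\nu'_i=\nu_i$. We have reached the following situation.

> $(*)$ The tables $P,P'\subset\mathbb R^n$ have the same outer normals $\nu_i$. If a regular line of $P$ has direction $v$ and code $w$, then some line of direction $v$ meets all the windows $W'_k$ of $w$.

## 5. Adding trajectories

**Proposition 6.** *Under $(*)$, we have $P'=\alpha P+\beta$ for some $\alpha>0$ and $\beta\in\mathbb R^n$.*

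The proof occupies this section.

### Sums of beams

For $0<\varepsilon\le1$ let $Q_\varepsilon=P+\varepsilon P'$, with billiard map $T_\varepsilon$. Its facet normals do not depend on $\varepsilon$. Index them by $I^*\supseteq I$. For every $j\in I^*$, let $b_j$ and $b'_j$ be the maxima of $x\cdot\nu_j$ on $P$ and $P'$, and define $s_j,s'_j$ by the formulas of §2. The reflections of $Q_\varepsilon$ satisfy
$$s_j^\varepsilon(x+\varepsilon x')=s_jx+\varepsilon s'_jx'. \tag{7}$$
For $i\in I$, the facet of $Q_\varepsilon$ with normal $\nu_i$ is $F_i+\varepsilon F'_i$. So a word in the alphabet $I$ has windows $W_k+\varepsilon W'_k$ for the table $Q_\varepsilon$.

Let $L_N(v)$ be the set of words $w_0\dots w_{N-1}$ of regular lines of $P$ with direction $v$. For $w\in L_N(v)$ put
$$D_w(v)=\bigcap_{0\le k<N}\pi_vW_k,\qquad D'_w(v)=\bigcap_{0\le k<N}\pi_vW'_k .$$
These are compact convex subsets of $v^\perp$. The first has nonempty interior, and the second is nonempty by $(*)$.

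The directions $v_0=v$, $v_{k+1}=R_{w_k}v_k$ satisfy $v_k\cdot\nu_{w_k}>0$. A line that crosses the relative interior of a facet of a convex polytope in the outward direction exits there. Hence the interior of $D_w(v)$ consists exactly of the lines of direction $v$ whose first $N$ letters in $P$ are $w$. For the same reason, all lines in the interior of $D_w(v)+\varepsilon D'_w(v)$ have first $N$ letters $w$ in $Q_\varepsilon$. These interiors are therefore disjoint for distinct $w$. Define
$$U_N^\varepsilon=\Big\{(v,y):\ y\in\bigcup_{w\in L_N(v)}\operatorname{int}\big(D_w(v)+\varepsilon D'_w(v)\big)\Big\}.$$
Passing to subwords and using (7), we get
$$T_\varepsilon^{\,j}\,U^\varepsilon_{M+N}\subset U_N^\varepsilon\qquad(0\le j<M). \tag{8}$$

The lines of direction $v$ that meet $Q_\varepsilon$ and are not in $U_N^\varepsilon$ have measure
$$d_N(v,\varepsilon)=\operatorname{vol}(\pi_vP+\varepsilon\pi_vP')-\sum_{w\in L_N(v)}\operatorname{vol}\big(D_w(v)+\varepsilon D'_w(v)\big).$$
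By Minkowski's theorem [9, §5.1], if $K,K'\subset\mathbb R^{n-1}$ are nonempty compact convex sets, then $\operatorname{vol}(K+\varepsilon K')$ is a polynomial in $\varepsilon\geq 0$ of degree at most $n-1$. Thus
$$d_N(v,\varepsilon)=\sum_{e=0}^{n-1}d_{N,e}(v)\,\varepsilon^e,\qquad |d_{N,e}(v)|\le C. \tag{9}$$
The bound on the coefficients is *independent of $N$ and $v$*, because the degree is bounded and $0\le d_N(v,\varepsilon)\le C$ for $0<\varepsilon\le1$.

### The sums fill the phase space

Let $B$ be the constant of Lemma 1 for the normals indexed by $I^*$.

**Lemma 7.** *For almost every $v$ and all $M,N\geq 1$, there is $\varepsilon_0>0$ with the following property. If $0<\varepsilon<\varepsilon_0$, every regular line $\ell$ of $Q_\varepsilon$ with direction $v$ satisfies*
$$\#\{0\le j<M:\ T_\varepsilon^{\,j}\ell\notin U_N^\varepsilon\}\le(n-1)BN .$$

*Proof.* Let $\mathcal F$ consist of the images of the affine hulls of the ridges of $P$ under the group generated by all the $s_j$, $j\in I^*$. Let $v$ satisfy the conclusion of Lemma 2 for $\mathcal F$.

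Suppose that lines $\ell_\rho$ of direction $v$ violate the bound, with $\varepsilon_\rho\to0$. Pass to a subsequence along which

- the letters $w_0,\dots,w_{M+N-1}\in I^*$ are fixed;
- the corresponding collision points converge to points $x_k$;
- the lines $\ell_\rho$ converge to a line $\ell$.

The successive directions $v_k$ are then fixed, and $v_k\cdot\nu_{w_k}>0$. Also $x_k\in P$ and $x_k\cdot\nu_{w_k}=b_{w_k}>0$, so $x_k\in\partial P$. The unfolded points $g_kx_k$ lie on $\ell$ in weakly increasing order.

If consecutive unfolded points coincide, then so do the corresponding $x_k$, since $s_{w_k}$ fixes $x_k$. Apply Lemma 1 with $x$ equal to this common point. It shows that at most $B$ indices give the same point of $\ell$. If $x_k$ lies on a ridge of $P$, then $g_kx_k\in\bigcup\mathcal F$. By Lemma 2, this happens for at most $(n-1)B$ indices $k$.

So for all but at most $(n-1)BN$ values of $j<M$, none of $x_j,\dots,x_{j+N-1}$ lies on a ridge. Fix such a $j$. Each of these points lies in the relative interior of a facet of $P$, where the supporting hyperplane is unique. Hence the word $u=w_j\dots w_{j+N-1}$ uses only letters of $I$, and it gives the first $N$ letters in $P$ of the line $g_j^{-1}\ell=(v_j,y)$. Thus $u\in L_N(v_j)$ and $y\in\operatorname{int}D_u(v_j)$.

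Write $T_{\varepsilon_\rho}^{\,j}\ell_\rho=(v_j,y_\rho)$, so that $y_\rho\to y$. Choose $y'\in D'_u(v_j)$. For large $\rho$ we have $y_\rho-\varepsilon_\rho y'\in\operatorname{int}D_u(v_j)$, and hence $T_{\varepsilon_\rho}^{\,j}\ell_\rho\in U_N^{\varepsilon_\rho}$. So $\ell_\rho$ satisfies the bound for large $\rho$, a contradiction. ∎

**Lemma 8.** *For every $N$ and almost every $v$, the polynomial $d_N(v,\cdot)$ is zero.*

*Proof.* Suppose not. Let $e$ be the least exponent for which some coefficient $d_{N,e}$ is nonzero on a set of positive measure, and fix such an $N$. All coefficients of lower order vanish almost everywhere, and $d_N\ge0$. Hence
$$\gamma:=\int d_{N,e}(v)\,dv>0 .$$
By minimality of $e$ and (9), for almost every $v$ we have
$$d_{M+N}(v,\varepsilon)\le C\varepsilon^e\qquad\text{for all $M$ and all }0<\varepsilon\le1. \tag{10}$$

Fix $M$ and put
$$S(v,\varepsilon)=\int_{\pi_vQ_\varepsilon}\#\{0\le j<M:\ T_\varepsilon^{\,j}(v,y)\notin U_N^\varepsilon\}\,dy .$$
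Since $T_\varepsilon$ preserves measure,
$$\int S(v,\varepsilon)\,dv=M\int d_N(v,\varepsilon)\,dv .$$
By (8), the integrand defining $S$ vanishes on $U^\varepsilon_{M+N}$. So (10) gives $\varepsilon^{-e}S\le CM$ almost everywhere. Lemma 7 and (10) give
$$\limsup_{\varepsilon\to0}\,\varepsilon^{-e}S(v,\varepsilon)\le C(n-1)BN$$
for almost every $v$. The reverse Fatou lemma now yields
$$M\gamma\le C(n-1)BN .$$
The right side does not depend on $M$. For large $M$ this is a contradiction. ∎

### Proof of Proposition 6

Let $Q=P+P'$. Say that a segment $[x,z]\subset Q$ *splits* if
$$x=x_1+x_2,\qquad z=z_1+z_2,\qquad x_1,z_1\in P,\quad x_2,z_2\in P',$$
with $z_1-x_1$ a scalar multiple of $z-x$. By compactness, a nondegenerate limit of segments that split also splits.

By Lemma 8, almost every line $\ell$ meeting $Q$ lies in $U^1_2$. Let $ij$ be its word. Then $T_1\ell$ is the sum of two parallel lines, one meeting $F_i$ and $F_j$, the other meeting $F'_i$ and $F'_j$. Adding the intersection points gives the entry and exit points of $T_1\ell$ in $Q$. So the chord of $T_1\ell$ splits. Thus almost every chord of $Q$ splits. By continuity, every chord through the interior of $Q$ splits.

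Let $x,z$ be distinct vertices of $Q$. The chord through $(1-\delta)x$ and $(1-\delta)z$ meets the interior, and it tends to $[x,z]$ as $\delta\downarrow0$. Hence $[x,z]$ splits.

A vertex $x$ of $Q$ has a *unique* decomposition $x=x_1+x_2$: a linear functional maximized on $Q$ only at $x$ has unique maximizers on $P$ and on $P'$. Using generic functionals, we also see that every vertex of $P$ occurs as some $x_1$, and every vertex of $P'$ as some $x_2$. For distinct vertices of $Q$ we can now write
$$z_1-x_1=t_{xz}(z-x).$$
Three distinct vertices $x,y,z$ are never collinear. So the identity
$$t_{xy}(y-x)+t_{yz}(z-y)+t_{zx}(x-z)=0$$
forces $t_{xy}=t_{yz}=t_{zx}$. All these numbers therefore have a common value $t$.

It follows that $P=tQ+\beta_0$ and $P'=(1-t)Q-\beta_0$ for some $\beta_0$. Widths add under Minkowski addition, so $|t|+|1-t|=1$. Both tables have interior, so $0<t<1$. Hence $P'$ is a positive homothetic image of $P$. ∎

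## 6. Proof of the Theorem

**(a) implies (c).** By Propositions 5 and 6, $n=n'$ and the original table $P'$ is a translate of $\alpha AP$, where $\alpha>0$ and $AR_i=R'_iA$. Labels are preserved, because the homothety in Proposition 6 preserves outer normals.

Since $R_i$ and $R'_i$ are orthogonal, $A^{\mathsf T}A$ commutes with every $R_i$. So every $\nu_i$ is an eigenvector of this positive definite symmetric matrix. Eigenvectors that are not orthogonal have the same eigenvalue. Hence $A^{\mathsf T}A$ is scalar on each $V_a$. The polar decomposition $A=O\,(A^{\mathsf T}A)^{1/2}$, with $O$ orthogonal, gives (c).

**(c) implies (b).** A map that is a positive scalar on each $V_a$ commutes with every $R_i$. It therefore carries billiard trajectories bijectively to billiard trajectories with the same codes. Isometries do the same.

**(b) implies (a).** This is immediate. ∎
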